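\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{defin}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Nm}{\operatorname{Nm}}

\begin{document}
\title{A SIX EXPONENTIALS THEOREM FOR HECKE OPERATORS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among the normalised Hecke operators at any three primes not
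dividing $Np$, two are analytically independent on any given irreducible
component of the $p$-adic Hecke algebra of tame level $N$. There is no
hypothesis on $p$, $N$ or the residual representation. At the same time we
show that the normalised eigenvalues at any three such primes determine a
newform of fixed level, including its weight, up to bounded ambiguity and
with boundedly many exceptions in each weight.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gouv\^ea and Mazur (\cite{GM}) showed that the modular forms of a fixed tame
level fill out a $p$-adic space of dimension at least three. Hecke operators
are the natural functions on this space, and one would like to know which of
them can serve as coordinates. On a given component some finite set of them
will do, because the Hecke algebra is noetherian. In favourable cases a good
set can be read off from the residual representation. For example, Nicolas
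and Serre (\cite{NS}) proved that the mod $2$ Hecke algebra of level one is
$\F_2[[T_3,T_5]]$, and Bella\"iche and Khare (\cite{BK}) obtained similar
structure theorems for $p\geq 5$. In such results the primes are chosen to
suit the component. Much less is known about primes fixed in advance. Hida
(\cite{Hi}) has studied the transcendence of individual Hecke operators on
ordinary families, and Calegari and Sardari (\cite{CS}) the vanishing of one
eigenvalue as the weight varies. These results do not rule out an analytic
relation between the operators at different primes.

For $GL_1$ the corresponding problem asks for the rank of a matrix of
$p$-adic logarithms of algebraic numbers. It belongs with Leopoldt's
conjecture, and the basic result is the six exponentials theorem (\cite{La},
\cite{S1}). In this paper we prove the analogue of that theorem for $GL_2$
over $\Q$.

More precisely, let $p$ be a prime, let $N$ be a positive integer prime to
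$p$, and let $\T$ be the completed Hecke algebra of tame level $N$. Let $\X$
be its rigid analytic generic fibre. Each irreducible component of $\X$ has
dimension three, and one dimension comes from twisting by characters. For
$l\nmid Np$ write $X^2-T_lX+D_l$ for the Hecke polynomial at $l$ and put
$$t_l=T_l^2/D_l\in\T.$$
This function is invariant under twisting. At a newform $f$ of weight $k$ its
value is $|a_l(f)|^2/l^{k-1}$. We say that two functions $g,h$ are
\textit{analytically independent} on a component if $dg\wedge dh$ does not
vanish identically on its smooth locus. Let $G_{Np}$ be the Galois group of
the maximal extension of $\Q$ unramified outside $Np\infty$.

\begin{thmA}
Let $l_1,l_2,l_3$ be distinct primes not dividing $Np$. On every irreducible
component of $\X$, two of the functions $t_{l_1},t_{l_2},t_{l_3}$ are
analytically independent. More precisely, there is a closed analytic subspace
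$\Y\subset\X$ of dimension at most two with the following properties.
\begin{enumerate}
\item The map $(D_{l_1},t_{l_1},t_{l_2},t_{l_3}):\X\to\mathbb{A}^4$ is
injective on the tangent space at every point outside $\Y$.
\item For fixed $a\geq 0$, the number of newforms of weight $k\geq2$ and
level dividing $Np^a$ which lie on $\Y$ is bounded independently of $k$.
\item If such a newform $f$ has no complex multiplication and does not lie on
$\Y$, then the restriction map
$$H^1(G_{Np},\ad^0\rho_f)\longrightarrow
\bigoplus_{i=1}^3H^1(\Q_{l_i},\ad^0\rho_f)$$
is injective.
\end{enumerate}
\end{thmA}

We prove this together with a statement which does not mention $p$.

\begin{thmB}
Let $M\geq1$ and let $l_1,l_2,l_3$ be distinct primes not dividing $M$.
Consider the newforms of all weights $k\geq2$ and of level dividing $M$.
There is a constant $C$ such that, after at most $C$ forms of each weight are
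discarded, the map
$$f\longmapsto\big(|a_{l_i}(f)|^2/l_i^{k-1}\big)_{i=1,2,3}$$
is at most $C$ to one.
\end{thmB}

Some forms must be discarded, since a form with complex multiplication by a
field in which the $l_i$ are inert maps to $(0,0,0)$. We expect both theorems
to hold with two primes in place of three. That would be the analogue of the
four exponentials conjecture, and we do not prove it.

The proof runs as follows. Suppose that the three functions $t_{l_i}$ are
pairwise dependent on a component $\ZZ$, so that they map $\ZZ$ to a curve.
A positive proportion of the newforms of level dividing $N$ lie on $\ZZ$, up
to twist. If Theorem B holds for $M=N$, the curve therefore carries
$\gg K^2$ algebraic points of logarithmic height $O(K)$. An auxiliary
polynomial and a Schwarz lemma show that this is too many. Thus Theorem B at
level $N$ implies Theorem A at tame level $N$, for every $p$. Conversely,
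Theorem A at $p$ and $N$ implies Theorem B at level $Np^a$, because the fibres
of a map of affinoids have boundedly many isolated points. Alternating the two
implications removes the primes of the level one at a time. This leaves the
case $N=1$, $p\leq7$. There every component contains an Eisenstein family,
and the usual six exponentials theorem applies.

The auxiliary polynomial and the extrapolation follow the method of Schneider
and Lang (\cite{La}). The induction on the level is modelled on the technique
of killing ramification used by Khare and Wintenberger (\cite{KW}). We count
classical points with an estimate of Harris (\cite{Ha}) for Iwasawa algebras,
in the manner of Calegari and Emerton (\cite{CE}).

\section{The Classical Case}

We fix embeddings of $\overline{\Q}$ in $\mathbb{C}$ and in every
$\overline{\Q}_p$. We also fix three distinct primes $l_1,l_2,l_3$, and use
the following notation:
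\begin{itemize}
\item[] $Q=l_1l_2l_3$.
\item[] $M$: a positive integer prime to $Q$.
\item[] $\FF(M)$: the set of normalised cuspidal newforms of weight at least
$2$, of level dividing $M$ and of any character.
\item[] $\FF(M,K)$: the subset of forms of weight at most $K$.
\end{itemize}
We have $|\FF(M,K)|=O(K^2)$. The number of forms of a given weight in
$\FF(M)$ with complex multiplication is bounded in terms of $M$.

\begin{defin}
For $f\in\FF(M)$ of weight $k$ and character $\chi$ put
$$t_i(f)=\frac{a_{l_i}(f)^2}{\chi(l_i)\,l_i^{k-1}},\qquad
t(f)=(t_1(f),t_2(f),t_3(f)).$$
\end{defin}

The number $l_i^{k-1}t_i(f)$ is an algebraic integer, and $t_i(f)\in[0,4]$ by
Deligne's theorem. The finite set $t(\FF(M,K))\subset\overline{\Q}^3$ is
stable under $\mathrm{Gal}(\overline{\Q}/\Q)$.

\begin{lem}\label{equi}
If $P\in\mathbb{C}[X_1,X_2,X_3]$ is non-zero, then the number of
$f\in\FF(M,K)$ with $P(t(f))=0$ is $o(K^2)$.
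\end{lem}

\begin{proof}
Fix $\chi$ modulo $M$ and let $k\to\infty$ with $\chi(-1)=(-1)^k$. By the
Eichler--Selberg trace formula, the joint eigenvalues of the three operators
$T_{l_i}/(\chi(l_i)l_i^{k-1})^{1/2}$ on $S_k(M,\chi)$ become equidistributed
in $[-2,2]^3$ for the product of the Plancherel measures
(\cite[\S\S3--5]{S3}). This measure is absolutely continuous. The zero set of
$P(x_1^2,x_2^2,x_3^2)$ is closed and has measure zero, so it contains $o(k)$
of the eigenvalues. Now sum over $\chi$ and $k$.
\end{proof}

\begin{lem}\label{siegel}
There is a constant $C_1$, depending only on $M$ and $Q$, with the following
property. For every $K\geq12$ there are an integer $1\leq L\leq C_1K^{2/3}$
and a non-zero $P\in\Z[X_1,X_2,X_3]$ which vanishes on $t(\FF(M,K))$, has
degree at most $L$ in each variable, and has coefficients of absolute value
at most $e^{C_1LK}$.
\end{lem}

\begin{proof}
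Let $\Sigma=t(\FF(M,K))$ and $n=|\Sigma|\geq1$. Take the least $L$ with
$(L+1)^3\geq2n$, and put $B=(L+1)^3(64Q^K)^L$. Consider the polynomials $P$
of degree at most $L$ in each variable with coefficients in
$\{0,1,\dots,B\}$. There are at least $(B+1)^{2n}$ of them. For $z\in\Sigma$
the number $Q^{KL}P(z)$ is an algebraic integer in $[0,B^2]$. Since
$(B+1)^{2n}>(B^2+1)^n$, two of these polynomials give numbers with the same
integer part for every $z$. Let $P$ be their difference. Then
$|Q^{KL}P(z)|<1$ for all $z\in\Sigma$. As $\Sigma$ is Galois stable, every
conjugate of the algebraic integer $Q^{KL}P(z)$ has absolute value less than
one. Hence $P(z)=0$.
\end{proof}

\section{The $p$-adic Case}

\subsection{The Completed Hecke Algebra}
Let $p\nmid Q$ be a prime and let $N$ be prime to $pQ$. Let $E/\Q_p$ be a
finite extension, with ring of integers $\OO$, uniformiser $\varpi$ and
residue field $\F$. Write $G=GL_2(\Z_p)$, write $C(G,E)$ for the continuous
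functions on $G$, and let $\varepsilon$ be the cyclotomic character. The
completed cohomology of the modular curves of tame level $N$ is
$$\widetilde H=H^1(\Gamma_1(N),C(G,E)),$$
on which $G$ acts by right translation. Let $\T$ be the completed
$\OO$-algebra of endomorphisms of $\widetilde H$ generated by the Hecke
operators away from $Np$. We recall the following standard facts (see
\cite[\S7]{E1} and \cite[\S2]{E2}).

\begin{enumerate}
\item[(a)] $\T$ is reduced and $\OO$-flat, and is a finite product of
complete noetherian local rings. It carries a continuous two-dimensional
pseudorepresentation $(T,D)$ of $G_{Np}$, whose values generate it
topologically and whose values at a Frobenius element are $T_l$ and $D_l$.
\item[(b)] $\widetilde H$ is an admissible Banach representation of $G$. Let
$U\subset G$ be an open subgroup and $W=\Sym^{k-2}\otimes\det^b$. Then
$\Hom_U(W,\widetilde H)$ is the first cohomology, with coefficients in
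$W^\vee$, of the modular curve with tame level $N$ and level $U$ at $p$. So
$\T$ acts on it semisimply. The systems of eigenvalues are those of classical
forms of weight $k$, twisted by a power of $\varepsilon$ determined by $k$
and $b$.
\item[(c)] Let $\X$ be the rigid generic fibre of $\T$. For every $a$ and
every $f\in\FF(Np^a)$, the representation $\rho_f$ is a point of $\X$. The
rigid group of continuous characters of $\Z_p^\times$ acts on $\X$ by
twisting.
\end{enumerate}

The irreducible components of $\X$ correspond to the minimal primes of $\T$
(\cite{Co}). We enlarge $E$ so that they are all geometrically irreducible.
We write $t_i=t_{l_i}\in\T$ and $t=(t_1,t_2,t_3)$. The value of $t$ at any
twist of $\rho_f$ is $t(f)$.

\begin{defin}
For $f\in\FF(Np^a)$ of weight $k$ let $x_f\in\X$ be the point
$\rho_f\otimes\varepsilon^{-\lfloor k/2\rfloor}$. Put $\delta=D_{l_1}\in\T$.
\end{defin}

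The point $x_f$ determines $f$, since $k-1$ is the difference of its
Hodge--Tate weights. For fixed $a$ the values $\delta(x_f)$ lie in a finite
set. Twisting by $\theta$ multiplies $\delta$ by $\theta(l_1)^2$. As
$\log_pl_1\neq0$, the derivative of $\delta$ in the twisting direction is
nowhere zero.

Let $\mathfrak r$ be the Jacobson radical of $\T$.

\begin{lem}\label{affinoid}
For each $a\geq0$ there is an integer $c\geq1$ such that the affinoid
$$\U_a=\{x\in\X:\ |\tau(x)|\leq|\varpi|^{1/c}\text{ for all }
\tau\in\mathfrak r\}$$
contains $\rho_f\otimes\varepsilon^b$ for all $f\in\FF(Np^a)$ and $b\in\Z$.
\end{lem}

\begin{proof}
Let $U=1+p^{a+2}M_2(\Z_p)$ and let $\mathfrak n$ be the maximal ideal of
$\OO[[U]]$. The dual $\mathcal M$ of the unit ball of $\widetilde H$ is
finitely generated over $\OO[[U]]$. So $\mathcal M/\mathfrak n\mathcal M$ is
finite, and $\mathfrak r^c\mathcal M\subset\mathfrak n\mathcal M$ for some
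$c$.

Let $x=\rho_f\otimes\varepsilon^b$. By (b) there are an algebraic
representation $V$ over a finite extension of $E$ and a non-zero
$\OO[[U]]$-linear map $\phi:\mathcal M\to V$ with
$\phi\circ\tau=\tau(x)\phi$ for all $\tau\in\T$. After scaling, $\phi$ takes
values in the standard lattice $V^0$, which satisfies
$\mathfrak nV^0\subset\varpi V^0$. For $\tau\in\mathfrak r$ and $n\geq1$ we
obtain
$$\tau(x)^{cn}\phi(\mathcal M)\subset\mathfrak n^nV^0\subset\varpi^nV^0.$$
Letting $n\to\infty$ gives $|\tau(x)|^c\leq|\varpi|$.
\end{proof}

\subsection{Classical Points on a Component}
In the next result the forms have level prime to $p$. This is what will allow
us to remove $p$ from the level.

\begin{prop}\label{many}
Let $\ZZ$ be an irreducible component of $\X$. For $K$ large, the number of
$f\in\FF(N,K)$ such that $\rho_f\otimes\varepsilon^b\in\ZZ$ for some $b\in\Z$
is $\gg K^2$.
\end{prop}

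\begin{proof}
Choose a non-zero $e\in\T$ which vanishes on all other components.

The group $\Gamma_1(N)$ acts on a tree with finite stabilisers and finite
quotient. Hence $\widetilde H$ is a quotient of a finite sum of copies of
$C(G,E)$. Being admissible, it also embeds in such a sum. There are therefore
continuous $G$-equivariant maps $\alpha,\beta$ for which the composite
$$\mu:\ C(G,E)\xrightarrow{\ \alpha\ }\widetilde H\xrightarrow{\ e\ }
\widetilde H\xrightarrow{\ \beta\ }C(G,E)$$
is non-zero. It commutes with right translations, so it is given by a
measure: $(\mu\varphi)(g)=\int\varphi(hg)\,d\mu(h)$. Let
$H=1+p^2M_2(\Z_p)$. After scaling $\alpha$ and composing it with a left
translation, we may assume that $\mu\in\OO[[G]]$ and that the restriction of
$\mu$ to $H$ has non-zero reduction $\nu\in\F[[H]]$.

Let $P_j\subset C(G,E)$ be the space of polynomials of degree at most $j$ in
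the four matrix entries. We claim that
\begin{equation}\label{rank}
\dim\mu(P_j)\gg j^4.
\end{equation}
Let $\overline P_j\subset C(G,\F)$ be the reduction of $P_j\cap C(G,\OO)$.
It has dimension $\binom{j+4}{4}$. Polynomials are dense in $C(G,E)$, so the
characteristic function $1_H$ lies in $\overline P_{j_0}$ for some $j_0$. Put
$$V_j=1_H\cdot\overline P_{j-j_0}\subset\overline P_j.$$
The restrictions of $\overline P_{j-j_0}$ to the cosets of $H$ all have the
same dimension. Hence $\dim V_j\geq\dim\overline P_{j-j_0}/[G:H]\gg j^4$.

Choose $m$ with $j<p^m\leq pj$ and put $H_m=1+p^{m+2}M_2(\Z_p)$. In the
coordinates $h=1+p^2y$, an integral valued polynomial of degree at most $j$
on $H$ is an $\OO$-combination of products $\prod_{i=1}^4\binom{y_i}{n_i}$
with $n_i\leq j$. By Lucas' congruence its reduction depends only on $y$
modulo $p^m$. Thus $V_j\subset C(H/H_m,\F)$. For $\varphi\in V_j$ the
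restriction of $\mu\varphi$ to $H$ is $\nu\varphi$.

The kernel of $\nu$ on $C(H/H_m,\F)$ is dual to
$\F[H/H_m]/\nu\F[H/H_m]$. Let $I$ be the augmentation ideal of $\F[[H]]$.
Since $H$ is uniform, the graded ring of $\F[[H]]$ is a polynomial ring in
four variables, and $I^{4p^m}$ maps to zero in $\F[H/H_m]$
(\cite[Chapter 7]{DDMS}). The symbol of $\nu$ is non-zero, so
$\F[[H]]/(\nu\F[[H]]+I^{4p^m})$ has dimension $O(p^{3m})=O(j^3)$. This is
Harris' estimate. It follows that the reduction of $\mu$ has rank $\gg j^4$
on $V_j$, which proves (\ref{rank}).

As a representation of $G$, the space $P_j$ is a sum of copies of
$W=\Sym^{k-2}\otimes\det^b$ with $2\leq k\leq j+2$ and $0\leq b\leq j$.
Summing over these $W$, we deduce from (\ref{rank}) that
$$\sum_W\dim W\cdot\operatorname{rank}\big(e\mid\Hom_G(W,\widetilde H)\big)
\gg j^4.$$
Here $\dim W\leq j+1$. In $\Hom_G(W,\widetilde H)$, both the dimension of the
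Eisenstein part and the multiplicity of each newform are bounded in terms of
$N$. So there are $\gg j^3$ pairs $(f,b)$, with $f\in\FF(N,j+2)$ and
$0\le b\le j$, such that $e$ is non-zero at the corresponding twist of
$\rho_f$. Such a twist lies on $\ZZ$, and each $f$ occurs in at most $j+1$
pairs.
\end{proof}

\subsection{Classical Points on a Hypersurface}
We use the following theorem of Lipshitz (\cite{Li}; see also \cite{Ba}).

\begin{thm}\label{lip}
Let $Y$ be an affinoid over $\mathbb{C}_p$ and let $\phi:Y\to\mathbb{A}^m$ be
a morphism. The number of isolated points in a fibre of $\phi$ is bounded
independently of the fibre.
\end{thm}

\begin{prop}\label{few}
Let $\Y\subset\X$ be a closed analytic subspace of dimension at most two
which is stable under twisting. For fixed $a$, the number of $f\in\FF(Np^a)$
of weight $k$ with $x_f\in\Y$ is bounded independently of $k$.
\end{prop}

\begin{proof}
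The function $\delta$ is non-constant on each irreducible component of $\Y$.
Indeed, a point which lies on just one component stays on it when twisted by
a character close to $1$. So the fibres of $\delta$ on $\Y$ have dimension at
most one. By Lemma \ref{affinoid}, the points $x_f\in\Y$ lie in the
intersection of $\U_a$ with finitely many of these fibres. Apart from
finitely many, they therefore lie on a finite union of reduced irreducible
affinoid curves.

Let $Y$ be one of these curves. There is a finite surjection $Y'\to Y$, with
$Y'$ a normal connected affinoid curve, such that $T$ is the trace of a
continuous representation on a locally free $\OO(Y')$-module of rank two
(\cite[Lemma 7.8.11]{BC}). By Sen's theorem (\cite{Sen}) the Sen polynomial
of this family has coefficients in $\OO(Y')$ and commutes with
specialisation. Its discriminant takes the value $(k-1)^2$ at any point above
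$x_f$, where $k$ is the weight of $f$. If the discriminant is constant, then
only one weight occurs on $Y$, and so only finitely many forms. Otherwise its
fibres are finite, and Theorem \ref{lip} bounds their size.
\end{proof}

The next result is not new. The lower bound is due to Gouv\^ea and Mazur
(\cite{GM}, \cite{E2}), the upper bound is a consequence of \cite{NT}, and
\cite{OA} treats $p=2$. We include the short deduction.

\begin{prop}\label{dim}
Every irreducible component of $\X$ has dimension three. If $f\in\FF(Np^a)$
has no complex multiplication, then the tangent space of $\X$ at any twist of
$\rho_f$ is $H^1(G_{Np},\ad\rho_f)$.
\end{prop}

\begin{proof}
The twists of a component $\ZZ$ form a finite union of components of the same
dimension. By Propositions \ref{many} and \ref{few}, this dimension is at
least three.

Let $f$ be without complex multiplication. As $\rho_f$ is absolutely
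irreducible, the tangent space at a twist of $\rho_f$ embeds in
$H^1(G_{Np},\ad\rho_f)$. Newton and Thorne (\cite{NT}) proved that the
Bloch--Kato Selmer group $H^1_f(\Q,\ad^0\rho_f)$ vanishes for every such $f$
and every $p$. Also $H^1_f(\Q,\Q_p)=0$. Hence $H^1(G_{Np},\ad\rho_f)$ embeds
in the sum over $l\mid Np$ of the local quotients $H^1/H^1_f$.

The Weil--Deligne representations of $\rho_f$ correspond to generic
representations, at $l\neq p$ by \cite{Ca} and at $p$ by \cite{Sa}. So
$H^0(\Q_l,\ad\rho_f(1))=0$ for all $l$. By local duality and the Euler
characteristic formula, the local quotient is zero for $l\neq p$ and has
dimension $4-1=3$ for $l=p$. Thus $\dim H^1(G_{Np},\ad\rho_f)\leq3$. By
Proposition \ref{many} every component contains a twist of such a $\rho_f$,
and both assertions follow.
\end{proof}

\section{Changing the Prime}

\begin{defin}
We write $\mathbf{A}(p,N)$ for the assertion that on every irreducible
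component of $\X$ two of $t_1,t_2,t_3$ are analytically independent.

We write $\mathbf{B}(M)$ for the assertion that there are a constant $C$ and
a subset $\mathcal E\subset\FF(M)$, with at most $C$ elements of each weight,
such that the fibres of $t$ on $\FF(M)\setminus\mathcal E$ have at most $C$
elements.
\end{defin}

\subsection{A Schwarz Lemma}
A function bounded by one on an open disc is very small on any smaller disc
where it has many zeros. We need the same statement for a component on which
$t$ has rank one. The component may be singular, and we deal with this by
using Rees' form of Izumi's theorem (\cite{Re}, \cite{HS}): if $w$ and $w'$
are divisorial valuations centred on the maximal ideal of a complete
noetherian local domain $A$, then $w\leq Cw'$ on $A$ for some constant $C$.

\begin{prop}\label{schwarz}
Let $\ZZ$ be an irreducible component of $\X$ on which $t_1$ is non-constant
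and $dt_1\wedge dt_2=dt_1\wedge dt_3=0$. There is a constant $\kappa>0$ with
the following property. Let $P\in\Z[X_1,X_2,X_3]$ vanish at $n$ distinct
points of $t(\ZZ\cap\U_0)$. Then $|P(t(x))|\leq p^{-\kappa n}$ for all
$x\in\ZZ\cap\U_0$.
\end{prop}

\begin{proof}
Let $\mathfrak p$ be the minimal prime of $\T$ defining $\ZZ$, and let $A$ be
the normalisation of $\T/\mathfrak p$. It is a complete local domain of
dimension four. A system of parameters $\varpi,y_1,y_2,y_3$ of
$\T/\mathfrak p$ makes $A$ a finite extension of $S=\OO[[y_1,y_2,y_3]]$, say
of generic degree $d$. Let $c$ be the integer defining $\U_0$ and put
$r=|\varpi|^{1/c}$. Then $|y_i|\leq r$ on $\ZZ\cap\U_0$.

Put $g=P(t)\in A$. We may assume $g\neq0$. Choose points $x_1,\dots,x_n$ of
$A$, lying above $\ZZ\cap\U_0$, with $g(x_j)=0$ and with the $t(x_j)$
distinct. They are rational over a finite extension $E'$ of $E$, with ring of
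integers $\OO'$. Put $A'=A\otimes_{\OO}\OO'$ and $S'=S\otimes_\OO\OO'$. Then
$A'[1/p]$ is normal, and $A'$ is a domain because $\ZZ$ is geometrically
irreducible.

We first show that $g$ vanishes on $n$ distinct divisors. By the principal
ideal theorem there is a height one prime $\mathfrak q_j$ of $A'$ with
$$t_1-t_1(x_j)\in\mathfrak q_j\subset\ker x_j.$$
It defines an irreducible divisor $\mathcal D_j$ in the generic fibre of
$A'$. At a general point of $\mathcal D_j$ both spaces are smooth, and no
other component of the zero locus of $t_1-t_1(x_j)$ passes through it. After
an extension of scalars there are then local coordinates $z_1,z_2,z_3$ in
which $t_1-t_1(x_j)$ is a power of $z_1$. The equation $dt_1\wedge dt_i=0$
says that $t_i$ depends only on $z_1$. So near this point $t_i$ is constant
on $\mathcal D_j$. Let $m_i$ be the minimal polynomial of this constant over
$E'$. By irreducibility $m_i(t_i)$ vanishes on all of $\mathcal D_j$, and in
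particular at the rational point $x_j$. Hence $m_i$ is linear and
$t_i-t_i(x_j)\in\mathfrak q_j$ for $i=1,2,3$. It follows that the primes
$\mathfrak q_j$ are distinct and that they all contain $g$.

Next we take the norm $\Nm g\in S$. The ring $S'$ is factorial, and
$\mathfrak q_j\cap S'$ has height one, so it is generated by an irreducible
element $h_j$. The order of $\Nm g$ along $h_j$ is the sum of the orders of
$g$ at the primes above $h_j$, weighted by the residue degrees. Therefore
$h_1\cdots h_n$ divides $\Nm g$ in $S'$. Let $\|\cdot\|_r$ be the Gauss norm
of radius $r$. Each $h_j$ has integral coefficients and has a zero in the
closed polydisc of radius $r$, so $\|h_j\|_r\leq r$. Hence
$\|\Nm g\|_r\leq r^n$. Let $v$ be the order valuation attached to the maximal
ideal of $S$. Since $r\geq|\varpi|$, every $F\in S$ satisfies
$$|\varpi|^{v(F)}\leq\|F\|_r\leq r^{v(F)}.$$
We conclude that $v(\Nm g)\geq n/c$.

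Finally let $w_1,\dots,w_s$ be the extensions of $v$ to the fraction field of
$A$. They are divisorial valuations centred on the maximal ideal. We have
$v(\Nm g)=\sum_id_iw_i(g)$, where the local degrees $d_i$ have sum $d$. So
$w_i(g)\geq n/(cd)$ for some $i$. By Izumi's theorem there is a constant $C$,
depending only on $A$ and $S$, such that
$$w_i(g)\geq\lambda:=n/(Ccd)\quad\text{for all }i.$$
Thus the characteristic polynomial $X^d+F_1X^{d-1}+\dots+F_d$ of $g$ over $S$
has $v(F_j)\geq j\lambda$. At $x\in\ZZ\cap\U_0$ this gives
$|F_j(x)|\leq r^{j\lambda}$, and so $|g(x)|\leq r^\lambda$.
\end{proof}

\subsection{From Newforms to Families}

\begin{thm}\label{BtoA}
$\mathbf{B}(N)$ implies $\mathbf{A}(p,N)$ for every prime $p\nmid NQ$.
\end{thm}

\begin{proof}
Suppose that no two of the $t_i$ are analytically independent on some
component $\ZZ$. By Proposition \ref{many} and Lemma \ref{equi}, the function
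$t_1$ is non-constant on $\ZZ$. So Proposition \ref{schwarz} applies. Put
$$\mathcal C=t(\ZZ\cap\U_0),\qquad\Sigma_K=t(\FF(N,K)).$$
By Proposition \ref{many} and Lemma \ref{affinoid}, there are $\gg K^2$ forms
$f\in\FF(N,K)$ with $t(f)\in\mathcal C$. By $\mathbf{B}(N)$ they give
$\gg K^2$ distinct points. Since $|\Sigma_K|=O(K^2)$, there is an $\eta>0$
such that for all large $K$
$$|\Sigma_K\cap\mathcal C|\geq2\eta\max(K^2,|\Sigma_K|).$$

Call a point of $\overline{\Q}^3$ \textit{heavy} if at least a proportion
$\eta$ of its Galois conjugates lie in $\mathcal C$. Let $\Omega_K$ be the
set of heavy points in $\Sigma_K$. The remaining orbits contribute at most
$\eta|\Sigma_K|$ points to $\Sigma_K\cap\mathcal C$. Hence for all large $K$
\begin{equation}\label{heavy}
|\Omega_K\cap\mathcal C|\geq\eta K^2.
\end{equation}

Let $K_0$ be large, and take $P$ and $L$ as in Lemma \ref{siegel} for $M=N$
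and $K=K_0$. We show by induction that $P$ vanishes on $\Omega_K$ for every
$K\geq K_0$. For $K=K_0$ this holds by construction. Assume it for $K$. By
(\ref{heavy}) and Proposition \ref{schwarz},
$$|P(z)|_p\leq p^{-\kappa\eta K^2}\quad\text{for all }z\in\mathcal C.$$
Let $z\in\Omega_{K+1}$, let $z_1,\dots,z_m$ be its conjugates, and consider
the rational integer
$$R=\prod_{j=1}^mQ^{(K+1)L}P(z_j).$$
Each factor is an algebraic integer, and at least $\eta m$ of the $z_j$ lie
in $\mathcal C$. Therefore
$$\operatorname{ord}_pR\geq\kappa\eta^2K^2m.$$
On the other hand $z_j\in[0,4]^3$, the coefficients of $P$ are at most
$e^{C_1LK}$, and $L\leq C_1K^{2/3}$. So
$$|R|\leq\exp(C_2K^{5/3}m),$$
where $C_2$ depends only on $N$ and $Q$. If $K_0$ was chosen large enough,
these two inequalities force $R=0$. Then $P$ vanishes at a conjugate of $z$,
and hence at $z$. This completes the induction.

By (\ref{heavy}) we now have $P(t(f))=0$ for at least $\eta K^2$ forms
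$f\in\FF(N,K)$, for every $K\geq K_0$. This contradicts Lemma \ref{equi}.
\end{proof}

This is where the method needs three primes. With two, Lemma \ref{siegel}
would only give $L=O(K)$, and the two estimates for $R$ would be of the same
order.

\subsection{From Families to Newforms}
Put $\Phi=(\delta,t_1,t_2,t_3):\X\to\mathbb{A}^4$. Let $\Y\subset\X$ be the
set of points at which $\Phi$ is not injective on the tangent space. It is
the support of the sheaf of relative differentials of $\Phi$, so it is a
closed analytic subspace.

\begin{lem}\label{Y}
The subspace $\Y$ is stable under twisting. If $\mathbf{A}(p,N)$ holds, then
$\dim\Y\leq2$.
\end{lem}

\begin{proof}
Twisting by a fixed character is an automorphism of $\X$ which preserves each
$t_i$ and multiplies $\delta$ by a constant. This gives the first assertion.

At a general point of a component, $\X$ is smooth of dimension three by
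Proposition \ref{dim}, and $dt$ has rank at least two by $\mathbf{A}(p,N)$.
The tangent vector in the twisting direction is killed by $dt$ and not by
$d\delta$. So $d\Phi$ has rank three there, and $\Y$ contains no component.
\end{proof}

\begin{thm}\label{AtoB}
$\mathbf{A}(p,N)$ implies $\mathbf{B}(Np^a)$ for every $a\geq0$.
\end{thm}

\begin{proof}
Let $\mathcal E$ be the set of $f\in\FF(Np^a)$ with $x_f\in\Y$. By Lemma
\ref{Y} and Proposition \ref{few}, it has boundedly many elements of each
weight. If $f\notin\mathcal E$, then $x_f$ is an isolated point of its fibre
under $\Phi$. It lies in the affinoid $\U_a$, and $\delta(x_f)$ lies in a
fixed finite set. By Theorem \ref{lip}, a given value of $t$ is therefore
taken at boundedly many such points $x_f$. Since $x_f$ determines $f$, the
result follows.
\end{proof}

\section{The Eisenstein Case and the Induction}

\subsection{Small Primes}
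In this subsection $N=1$ and $p\in\{2,3,5,7\}$, with $p\nmid Q$. The following
description of $\T$ is well known (compare \cite{NS}, \cite{BK}).

\begin{lem}\label{ball}
Each local factor of $\T$ is a power series ring in three variables over
$\OO$. Its generic fibre contains a family of points
$\theta\otimes(1\oplus\psi)$, where $\theta$ is fixed and $\psi$ runs over a
connected component of the space of characters of $\Z_p^\times$.
\end{lem}

\begin{proof}
By Proposition \ref{many}, every maximal ideal of $\T$ comes from a twist of
a form of level one. For $p\leq7$ the semisimplified residual representation
of such a form is a sum of powers of the mod $p$ cyclotomic character
(\cite{S2}). So $(T,D)$ factors through $\Gamma=\mathrm{Gal}(F/\Q)$, where
$F$ is the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside
$p\infty$.

We claim that $\Gamma$ is topologically generated by two elements $\sigma$
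and $\gamma$, where $\sigma$ has order $p-1$ if $p$ is odd and is a complex
conjugation if $p=2$. For $p=2$ this holds because the Frattini quotient of
$\Gamma$ is $\mathrm{Gal}(\Q(\mu_8)/\Q)$. For $p$ odd write
$\Gamma=\Gamma_0\rtimes\langle\sigma\rangle$ with $\Gamma_0$ pro-$p$. The
field $\Q(\mu_p)$ has class number one, so the Frattini quotient of
$\Gamma_0$ is Kummer dual to the group of $p$-units modulo $p$-th powers.
Each character of $\langle\sigma\rangle$ occurs in that group at most once.
The Frattini quotient is thus a cyclic $\F_p[\sigma]$-module, and we take
$\gamma$ to lift a generator.

On a local factor $\T_{\mathfrak m}$ the functions $T(\sigma)$ and
$D(\sigma)$ are constant. Indeed the eigenvalues of $\sigma$ are the
Teichm\"uller lifts of the residual ones if $p$ is odd, and are $1,-1$ if
$p=2$. The positive words in $\sigma$ and $\gamma$ are dense in $\Gamma$. The
trace and determinant of such a word are universal integral polynomials in
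$T(\sigma)$, $D(\sigma)$ and
$$T(\gamma),\qquad D(\gamma),\qquad T(\sigma\gamma).$$
So these last three elements generate $\T_{\mathfrak m}$ topologically. By
Proposition \ref{dim}, $\T_{\mathfrak m}$ is a power series ring in them,
after subtracting constants.

It follows that every two-dimensional representation of $\Gamma$ with the
given residual semisimplification and the given eigenvalues of $\sigma$
defines a point of $\T_{\mathfrak m}$. The sums of two characters with these
properties include a family of the required form.
\end{proof}

We recall the $p$-adic six exponentials theorem (\cite{S1}). Let $u_1,u_2$
and $v_1,v_2,v_3$ be two $\Q$-linearly independent families in
$\mathbb{C}_p$, with $|u_iv_j|<p^{-1/(p-1)}$ for all $i,j$. Then at least one
of the numbers $\exp(u_iv_j)$ is transcendental.

\begin{prop}\label{seed}
$\mathbf{A}(p,1)$ holds for every $p\in\{2,3,5,7\}$ not dividing $Q$.
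\end{prop}

\begin{proof}
Let $\ZZ$ be the generic fibre of a local factor $\T_{\mathfrak m}$, and
suppose that no two of the $t_i$ are analytically independent on $\ZZ$.
Parametrise the characters $\psi$ of Lemma \ref{ball} by $\OO[[s]]$, where
$1+s$ is the value of $\psi$ at a topological generator of $1+2p\Z_p$. On
this family
\begin{equation}\label{eis}
t_i=\psi(l_i)+\psi(l_i)^{-1}+2.
\end{equation}
Let $c_i\in\OO$ be the value at $s=0$, and put $q_i=t_i-c_i\in\mathfrak m$.
The image of $q_1$ in $\OO[[s]]$ is non-zero modulo $\varpi$. So the map
$\OO[[X_1,X_2,X_3]]\to\OO[[s]]$ sending $X_i$ to $q_i$ is finite. Let $J$ be
its kernel.

Choose a point $x_0$ of the family at which $dt_1/ds\neq0$. Near $x_0$ the
function $t_1$ is part of a system of coordinates on $\ZZ$, and $t_2,t_3$ are
functions of $t_1$ alone. Every value of $t_1$ close to $t_1(x_0)$ is taken
on the family. So for $F\in J$ the element $F(q_1,q_2,q_3)$ of
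$\T_{\mathfrak m}$ vanishes near $x_0$, and is therefore zero. By finiteness
and lying over, for \emph{every} $x\in\ZZ$ there is a character $\psi$ in the
family such that $t_1(x),t_2(x),t_3(x)$ are given by (\ref{eis}).

Apply this to a point $x=\rho_f\otimes\varepsilon^b\in\ZZ$ with $f\in\FF(1)$.
The three numbers $\psi(l_i)$ are then algebraic. They have complex absolute
value one, since $t_i(f)\in[0,4]$. Write $\psi(z)=\exp(u\log z)$ for $z$
near $1$. For $m$ sufficiently divisible, the numbers $v_i=\log l_i^m$ are
small and $\Q$-linearly independent, and all of $\exp(v_i)=l_i^m$ and
$\exp(uv_i)=\psi(l_i)^m$ are algebraic. The six exponentials theorem gives
$u\in\Q$. Then $\psi(l_1)^m=l_1^{um}$ for suitable $m$, and so $u=0$. Thus
$\psi$ has finite order.

By Lemma \ref{affinoid} we have $|q_1(x)|\leq|\varpi|^{1/c}$. On the family,
$|q_1|\to1$ as $|s|\to1$. Hence only finitely many characters of finite order
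can arise, and $t(f)$ lies in a fixed finite set. By Proposition \ref{many}
this holds for $\gg K^2$ forms $f\in\FF(1,K)$, contrary to Lemma \ref{equi}.
\end{proof}

\subsection{Analytic Independence}
We can now prove the two theorems of the introduction.

\begin{thm}[Theorem B]\label{B}
$\mathbf{B}(M)$ holds for every positive integer $M$ prime to $Q$.
\end{thm}

\begin{proof}
We use induction on the number of prime factors of $M$. At least one of the
primes $2,3,5,7$ does not divide $Q$. Proposition \ref{seed} for this prime,
together with Theorem \ref{AtoB} for $a=0$, gives $\mathbf{B}(1)$.

If $M>1$, write $M=Np^a$ with $p\nmid N$ and $a\geq1$. By induction
$\mathbf{B}(N)$ holds. Theorem \ref{BtoA} gives $\mathbf{A}(p,N)$, and
Theorem \ref{AtoB} gives $\mathbf{B}(M)$.
\end{proof}

\begin{thm}[Theorem A]
Let $p\nmid N$ and let $Np$ be prime to $Q$. Then $\mathbf{A}(p,N)$ holds.
The subspace $\Y$ of \S4.3 has dimension at most two, and:
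\begin{enumerate}
\item $\Phi$ is injective on the tangent space at every point outside $\Y$.
\item For fixed $a$, the number of $f\in\FF(Np^a)$ of weight $k$ lying on
$\Y$ is bounded independently of $k$.
\item If $f\in\FF(Np^a)$ has no complex multiplication and does not lie on
$\Y$, then $H^1(G_{Np},\ad^0\rho_f)$ injects into
$\bigoplus_{i=1}^3H^1(\Q_{l_i},\ad^0\rho_f)$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorems \ref{B} and \ref{BtoA} give $\mathbf{A}(p,N)$, and then Lemma
\ref{Y} bounds the dimension of $\Y$. Part (1) is the definition of $\Y$.
Part (2) follows from Proposition \ref{few}, as $\Y$ is stable under
twisting.

For part (3), let $\xi$ be a class in the kernel. By Proposition \ref{dim} it
is a tangent vector to $\X$ at $\rho_f$. The corresponding first order
deformation is trivial at each $l_i$, so it does not change the
characteristic polynomials of Frobenius at these primes. Hence
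$d\Phi(\xi)=0$, and $\xi=0$ by part (1).
\end{proof}

Part (3) has a dual form which is closer to Leopoldt's conjecture. Put
$V=\ad^0\rho_f$, and consider the classes in $H^1(\Q,V(1))$ which satisfy the
Bloch--Kato condition at every prime other than $l_1,l_2,l_3$. These play the
part of the $Q$-units, and in weight two Flach (\cite{Fl}) constructed
classes of this kind. By Poitou--Tate duality, the cokernel of their
localisation map to the two-dimensional space $H^1_f(\Q_p,V(1))$ is dual to a
quotient of the kernel in part (3). So this $p$-adic regulator map is
surjective for all but boundedly many $f\in\FF(Np^a)$ of each weight.

\end{document}
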